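\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{prop}[theorem]{\sc Proposition}
\newtheorem{cor}[theorem]{\sc Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Bistable fronts without a speed in 1d]{Nonexistence of spreading speeds for bistable\\ reaction-diffusion equations in i.i.d.\ media in 1d}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth bistable reaction on the line, made of two tiles chosen by independent coin tosses, for which the state $1$ invades the whole line but has no asymptotic speed. Homogenization fails along every sequence of scales, even weakly and in probability. We also show that the speed fails to exist for a generic stationary ergodic arrangement of the same two tiles.
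\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper deals with the large time behavior of solutions of the reaction-diffusion equation
\begin{equation}\label{eq:RD}
\partial_t u=\partial^2_{xx}u+f(x,u,\omega)\qquad\hbox{in $(0,+\infty)\times\R$,}
\end{equation}
where $f$ is a random field, stationary and ergodic in $x$. The reaction is bistable at every point: $f(x,\cdot,\omega)$ has the stable zeros $0$ and $1$, one unstable zero between them, and positive integral over $[0,1]$. Suppose that a solution issued from a compactly supported or front-like datum converges locally uniformly to $1$. Do its level sets then move with a deterministic asymptotic speed? We prove that the answer is negative, even for an i.i.d.\ environment. The precise statements are in Section \ref{sec:results}.\smallskip

In homogeneous media the existence of the speed goes back to \cite{FM77,AW78}. Periodic media on the line are also well understood, whatever the shape of $f$. Ducrot, Giletti and Matano \cite{DGM14} proved that, as soon as one compactly supported datum invades, the solution with a Heaviside datum converges to a propagating terrace, that is, to a finite stack of pulsating fronts, each with its own positive speed. See \cite{GM20} for extensions.

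In random media, deterministic speeds were first obtained for KPP reactions by G\"artner and Freidlin \cite{GF79}, see also \cite{LS05,BN12}. Ignition reactions on the line were treated by Nolen and Ryzhik \cite{NR09} and by Zlato\v s \cite{Z13,Z17}. For results in higher dimensions we refer to \cite{LZ19,ZZ22}.

For bistable reactions, the closest work to ours is \cite{Z17}. There $f$ is assumed to lie between two homogeneous reactions, the lower one having positive integral. Under an additional quantitative relation between the two, there is a unique transition front, and it has a deterministic speed in stationary ergodic media. The same paper settles a conjecture of \cite{DHZ17} by constructing a periodic bistable reaction for which the transition from $0$ to $1$ widens linearly in time. A single speed for all levels thus cannot be expected. That example is periodic, however, and so it falls within the terrace theory. These results leave open whether invasion in a random medium always takes place with deterministic speeds, when the speed is allowed to depend on the level.

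There are reasons to expect a positive answer. A front on the line has to cross all the obstacles one after the other, and an ergodic average of nonnegative crossing times always has a limit in $[0,+\infty]$. Moreover, for the related Hamilton-Jacobi equations, homogenization can fail in the plane \cite{Zil17} but holds on the line without any convexity, see \cite{ATY16,Gao16,Jin26} and the references therein.\smallskip

The new feature of our example is that the delays caused by different obstacles overlap in time. A first front, of small amplitude, crosses the medium without being stopped. In each obstacle it starts a slow process, at the end of which that obstacle becomes permeable to the main front. All these processes run simultaneously. The time that the main front needs to cross $n$ tiles is therefore comparable to $n$ plus the \emph{largest} delay among them. When the delays have tails of order $1/t$, the largest one is of order $n$ and remains random on this scale. This should be compared with random walks in random environments \cite{KKS75}, where the delays add up and the same tails give speed zero.

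Several ingredients of the construction are known. The slow process is the exponentially slow motion of a balanced transition layer, studied by Carr and Pego \cite{CP89} and by Fusco and Hale \cite{FH89}. The main front is stopped by an almost inert gap, as in Lewis and Keener \cite{LK00}. Our model reaction is a smoothed version of McKean's piecewise linear one \cite{McK70}, with several steps. We learned from \cite{Z17} that a reaction which is bistable at each point can behave like a multistable one. The device of making its integral positive by adding mass away from the graph of a blocking solution also comes from that paper. We need these effects in a quantitative form, and all the required estimates are proved below.

We point out two limits of the example. The reaction is not a cubic polynomial in $u$, and we do not settle the question within that class. Also, the result concerns the levels above a threshold $\delta$, which is arbitrarily small but is fixed before the medium is chosen.\smallskip

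Section \ref{sec:prelim} contains the statements and a reduction to a multistable equation. The multistable reaction is defined in Section \ref{sec:model}. In Section \ref{sec:det} we estimate the passage times for an arbitrary arrangement of the tiles, and in Section \ref{sec:random} we deduce the main theorems. The reduction is proved in Appendix \ref{app:reduction}, and the comparison principle in Appendix \ref{app:PDE}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Setting and main results}\label{sec:results}

Let $\Omega:=\{0,1\}^{\Z}$ and $L\in\N$. We call $f:\R\times[0,1]\times\Omega\to\R$ a \emph{tiled function} if $f(\cdot,\cdot,\omega)$ is of class $C^\infty$ for every $\omega$ and there are $f_0,f_1:[0,L]\times[0,1]\to\R$ such that
\[
f(x,u,\omega)=f_{\omega_k}(x-kL,u)\qquad\hbox{for $x\in[kL,(k+1)L]$ and $k\in\Z$.}
\]
The $k$-th tile $[kL,(k+1)L]$ is \emph{plain} if $\omega_k=0$ and \emph{marked} if $\omega_k=1$.

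\begin{definition}
A tiled function $f$ is a \emph{bistable medium} if there is $\kappa>0$ such that, for every $(x,\omega)$, the function $f(x,\cdot,\omega)$ has the following properties:
\begin{itemize}
\item[(B1)] it vanishes at $0$, at $1$ and at a point $\theta=\theta(x,\omega)\in(0,1)$, it is negative in $(0,\theta)$ and positive in $(\theta,1)$;
\item[(B2)] its derivative is at most $-\kappa$ at $0$ and at $1$, and at least $\kappa$ at $\theta$;
\item[(B3)] its integral over $[0,1]$ is at least $\kappa$.
\end{itemize}
\end{definition}

In particular, each equation obtained by freezing $x$ in $f$ has a traveling front with positive speed.

For $D>0$, let $\mathscr I(D)$ be the set of measurable $u_0:\R\to[0,1]$ which vanish on some half-line $[x_0,+\infty)$ and satisfy $u_0\ge3/4$ on some interval of length $D$. This set contains both compactly supported and Heaviside data. If $u$ solves \eqref{eq:RD} with $u(0,\cdot)=u_0$, we measure the position of the level $\lambda\in(0,1)$ by
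\[
X^-_\lambda(t):=\sup\{r\ge0:\ u(t,\cdot)\ge\lambda\hbox{ in }[-r,r]\},\qquad
X^+_\lambda(t):=\sup\{x\ge0:\ u(t,x)\ge\lambda\},
\]
where $\sup\varnothing:=0$. Clearly $X^-_\lambda\le X^+_\lambda$. For $\alpha\in(0,1)$, we denote by $\P_\alpha$ the product measure on $\Omega$ under which each tile is plain with probability $\alpha$.

\begin{theorem}\label{thm:main}
Let $\delta\in(0,1/2)$. There exist a bistable medium $f$ and constants $\alpha_c\in(0,1)$, $D>0$ and $C\ge1$ such that the following holds for every $u_0\in\mathscr I(D)$, $\lambda\in[\delta,1)$ and $X\in\{X_\lambda^-,X_\lambda^+\}$.
\begin{itemize}
\item[(i)] $\P_{\alpha_c}$-almost surely, $u(t,\cdot)\to1$ locally uniformly as $t\to+\infty$, and
\[
\liminf_{t\to+\infty}\frac{X(t)}t=0,\qquad\limsup_{t\to+\infty}\frac{X(t)}t\ge\frac1C.
\]
\item[(ii)] For every $s\in(0,1/C]$ and all sufficiently large $t$,
\[
\frac sC\le\P_{\alpha_c}\big(X(t)\le st\big)\le Cs.
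\]
In particular, $X(t)/t$ does not converge in law to a constant along any sequence $t\to+\infty$.
\end{itemize}
\end{theorem}

To obtain a field which is stationary and ergodic under all real translations, one shifts $f$ by an independent variable uniformly distributed in $[0,L)$. Our results remain true for this field, with $D+L$ in place of $D$ and a larger $C$. Indeed, the corresponding translates of $u_0$ all lie between two fixed elements of $\mathscr I(D)$, and moving the origin changes $X^\pm_\lambda$ by at most $L$.

\begin{cor}\label{cor:hom}
In the medium of Theorem \ref{thm:main}, with law $\P_{\alpha_c}$, let $u^\eps$ solve
\[
\partial_tu^\eps=\eps\,\partial^2_{xx}u^\eps+\eps^{-1}f(x/\eps,u^\eps,\omega),\qquad u^\eps(0,\cdot)=\mathbf 1_{(-\infty,0]}.
\]
There is $\phi\in C_c^\infty(\R)$ such that $\int u^\eps(1,x)\phi(x)\,dx$ does not converge in probability to a constant along any sequence $\eps\to0^+$.
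\end{cor}

\begin{proof}
We have $u^\eps(t,x)=u(t/\eps,x/\eps)$, where $u_0=\mathbf 1_{(-\infty,0]}$. Let $s:=1/(4C)$ and take $\phi\ge0$ with integral $1$ and support in $(s,2s)$. Apply Theorem \ref{thm:main}-(ii) to $X^+_\delta$ and to $X^-_{1-\delta}$. For small $\eps$, the integral is at most $\delta$ with probability at least $s/C$, and it is at least $1-\delta$ with probability at least $1/2$.
\end{proof}

The second theorem concerns other laws. It shows that the rate of invasion jumps at $\alpha_c$. It also shows that, among ergodic laws, the absence of a speed requires no tuning. Let $\mathscr M$ be the compact space of shift-invariant probability measures on $\Omega$, with the weak topology.

\begin{theorem}\label{thm:other}
The medium and the constants in Theorem \ref{thm:main} can be chosen so that the following also holds, for the same $u_0$, $\lambda$ and $X$.
\begin{itemize}
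\item[(i)] $\P_\alpha$-almost surely,
\[
\liminf_{t\to+\infty}\frac{X(t)}t\ge\frac1C\quad\hbox{if $\alpha<\alpha_c$},\qquad\quad
\lim_{t\to+\infty}\frac{\log X(t)}{\log t}=\frac{\log\alpha}{\log\alpha_c}\in(0,1)\quad\hbox{if $\alpha>\alpha_c$}.
\]
\item[(ii)] There is a dense $G_\delta$ subset of $\mathscr M$, made of ergodic measures, such that for each $\P$ in it there are sequences $t_j,t_j'\to+\infty$ with
\[
\P\big(X(t_j)\ge t_j/C\big)\to1\qquad\hbox{and}\qquad X(t_j')/t_j'\to0\ \hbox{ in probability.}
\]
\end{itemize}
\end{theorem}

\subsection{Strategy of the proof}\label{sec:outline}

We first remove the constraints (B1)--(B3). The next result, proved in Appendix \ref{app:reduction}, says that an arbitrary reaction can be turned into a bistable one by a change of variables. The correspondence is exact away from the states $0$ and $1$. We need this because the slow process is driven by exponentially small forces.

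\begin{prop}\label{prop:reduction}
Let $0<\nu\le\eta<1/4$, and let $g=g(y,v,\omega)$ be a tiled function with $g=-v$ for $v\in[0,\eta]$ and $g=1-v$ for $v\in[1-\eta,1]$. There exist a bistable medium $f$ with the same $L$, an increasing diffeomorphism $Y$ of $\R$ fixing every integer, and a smooth family $\Phi(x,\cdot)$ of increasing diffeomorphisms of $[0,1]$ with
\begin{equation}\label{eq:Phi}
|\Phi(x,v)-v|\le\nu,\qquad\qquad\Phi(x,v)=v\quad\hbox{for $v\ge1-\eta/4$},
\end{equation}
such that $u(t,x)=\Phi\big(x,v(t,Y(x))\big)$ solves \eqref{eq:RD} if and only if $v$ solves
\begin{equation}\label{eq:v}
\rho(y)\,\partial_tv=\partial^2_{yy}v+g(y,v,\omega)+b_0(y,v)+b_1(y,v)\,\partial_yv+b_2(y,v)\,(\partial_yv)^2.
\end{equation}
Here $Y,\Phi,\rho,b_0,b_1,b_2$ do not depend on $\omega$. The last four are smooth, $1$-periodic in $y$, and satisfy:
\begin{itemize}
\item[(E1)] $1/2\le\rho\le2$;
\item[(E2)] $|b_1|,|b_2|\le\nu$, and $b_1=b_2=0$ for $v\in[\eta,1-\eta]$;
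\item[(E3)] $b_0\ge0$, and $b_0=0$ for $v\le1-\nu\dist(y,\Z)$.
\end{itemize}
\end{prop}

We apply this to a reaction $g$ which, on plain tiles, is homogeneous and has stable zeros $0<p<q<1$, with $q<\delta$. The states $p$ and $q$ are exactly balanced. A marked tile contains a \emph{source}, which lifts the solution from $p$ to slightly above $q$, followed by a long \emph{gap}, in which the reaction almost vanishes above $p$. The invasion has three stages.
\begin{enumerate}
\item A front from $0$ to $p$ crosses all the tiles at a positive speed.
\item Each source that it reaches emits to the left a layer between $p$ and $q$. This layer needs a time of order $e^{R/2}$ to cross a run of plain tiles of length $R$.
\item The main front, which brings the solution to $1$, is stopped by a gap while the state behind the gap is $p$. It crosses the gap in bounded time once that state is $q$.
\end{enumerate}
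The main point is to prove matching upper and lower bounds in the second stage, up to constant factors. The upper bound has to hold without any help from the main front, and the lower bound has to hold even if the main front is waiting at the gap from the start. These are Propositions \ref{prop:fill} and \ref{prop:block}. The rest of the proof is an elementary study of the longest run in a sequence of coin tosses.

\section{The model reaction}\label{sec:model}

Fix $p>0$ such that $1/p\in\N$ and $p\le\min\{1/100,\delta/3\}$, and set
\[
q:=2p,\qquad\beta:=\frac p{32},\qquad\ell:=\frac4\beta,\qquad L:=\ell+9,\qquad\eta:=\frac1{100L^2},\qquad\hat q:=q+2\eta.
\]
Note that $\ell\in\N$ and $\eta\ell\le\beta/400$. Let $m:\R\to\R$ be smooth and nondecreasing, with
\begin{equation}\label{eq:m}
m=0\ \hbox{ in $(-\infty,p/8]$},\qquad m=p\ \hbox{ in $[p/4,5p/4]$},\qquad m=q\ \hbox{ in $[7p/4,+\infty)$}.
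\end{equation}
We also require $m(v)<v$ in $(p,3p/2)$ and $m(3p-v)=3p-m(v)$ in $[p,q]$. Next, we choose three smooth functions on $[0,1]$.
\begin{itemize}
\item The \emph{plain reaction} $g_0$ equals $m(v)-v$ in $[0,\hat q]$ and $1-v$ in $[1-\eta,1]$. It satisfies $g_0\ge-3\eta$ in $[q-\eta,1]$, $g_0>0$ in $[5p/2,1)$ and $g_0\ge6$ in $[1/32,1/2]$.
\item The \emph{gap reaction} is $g_1:=\vartheta g_0$. The cutoff $0\le\vartheta\le1$ equals $1$ in $[0,3p/4]\cup[1-\eta,1]$, vanishes in $[p,5p/2]$, is positive in $[3p,1]$, and is chosen so that $g_1\le2\eta$ in $[p,1]$. Note that $g_1\ge0$ in $[p/2,1]$.
\item The \emph{source reaction} $g_2\ge\max\{g_0,g_1\}$ agrees with $g_0$ outside $(p/2,3p)$. It satisfies $g_2\ge6$ in $[3p/4,q+\eta]$ and $g_2(\hat q)=0$.
\end{itemize}
Pick $d\in(0,1)$ with $2d\max g_2\le\beta/16$. On a plain tile we set $g(y,\cdot):=g_0$. On a marked tile, identified with $[0,L]$, we set
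\[
g(y,\cdot):=\begin{cases}
g_0&\hbox{if $y\in[0,4]\cup[L-1,L]$},\\
g_2&\hbox{if $y\in[5,7]$ or $y=L-1-d$},\\
g_1&\hbox{if $y\in[8,L-1-2d]$}.
\end{cases}
\]
On each of the four remaining intervals, $g(y,\cdot)$ is a convex combination of the two functions prescribed at the endpoints, with smooth weights that are flat at the endpoints. This defines a tiled function. We drop $\omega$ from the notation and list the properties that we will use.
\begin{itemize}
\item[(G1)] For every $y$, the function $g(y,\cdot)$ is at least $g_0$ in $[0,3p/4]$, at least $-3\eta$ in $[q-\eta,1]$, and at least $g_1>0$ in $[1/32,1)$. Moreover $g(y,\hat q)\le0$.
\item[(G2)] $g(y,\cdot)=g_0$ if $|y-y_k|\le1$ for some $k\in\Z$, where $y_k:=kL+2$.
\item[(G3)] On a marked tile, $g(y,\cdot)\ge g_0$ for $y\in[0,7]\cup[L-1-d,L]$. Moreover $g\ge0$ in $[5,L-1-d]\times[p/2,1]$, and $g\ge6$ in $[5,7]\times[3p/4,q+\eta]$.
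\item[(G4)] On a marked tile, the continuous function $\Gamma(y):=\max_{v\in[p,1]}g(y,v)\ge0$ satisfies
\[
\int_8^{L-1}\Gamma(y)\,dy\le2\eta\ell+2d\max g_2\le\frac\beta8.
\]
\end{itemize}

We will need two profiles associated with $g_0$. The first is the standing layer between $p$ and $q$. By the symmetry of $m$, the integral $\int_p^v(s-m(s))\,ds$ is positive for $v\in(p,q)$ and has double zeros at $p$ and $q$. It is at most $p^2/2$. Solving $(U')^2=2\int_p^U(s-m(s))\,ds$ with $U(0)=3p/2$, we obtain $U:\R\to(p,q)$ such that
\begin{equation}\label{eq:U}
U''-U+m(U)=0,\qquad0<U'\le p,\qquad U(-\infty)=p,\quad U(+\infty)=q,\quad U'(\pm\infty)=0.
\end{equation}
We define $z_0>0$ by $U(-z_0)=9p/8$. By symmetry, $U(z_0)=15p/8$.

The second profile is the classical truncated front of \cite{AW78}.

\begin{lemma}\label{lem:phi}
There exist $c_0,z_*>0$ and a decreasing solution of $\varphi''+c_0\varphi'+g_0(\varphi)=0$ in $[0,z_*]$ such that $\varphi(0)=3p/4$, $\varphi'(0)=0$, $\varphi(z_*)=0$ and $|\varphi'|\le1$.
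\end{lemma}

\begin{proof}
Extend $g_0$ by $-v$ for $v<0$. We have $g_0>0$ in $[p/4,3p/4]$, with integral $p^2/4$, while $g_0\ge-v$ in $[0,p/4]$. Hence $0<\int_v^{3p/4}g_0\le p^2$ for $v\in[0,3p/4)$. For $c_0=0$, the solution of the Cauchy problem satisfies $\varphi''(0)<0$ and $(\varphi')^2=2\int_\varphi^{3p/4}g_0$. It therefore decreases and reaches $0$ at a finite point, with negative slope, and $|\varphi'|<2p$ up to that point. These properties persist for small $c_0>0$.
\end{proof}

From now on, $f$ is the bistable medium given by Proposition \ref{prop:reduction} for this $g$, this $\eta$ and
\[
\nu:=\min\{\eta,c_0/6\}.
\]
We also set
\[
D:=2z_*+L+5,\qquad\Lambda:=e^{L/2},\qquad\alpha_c:=1/\Lambda.
\]

\section{Deterministic estimates}\label{sec:det}

In this section $\omega\in\Omega$ is arbitrary, and $v$ is a solution of \eqref{eq:v} with values in $[0,1]$, continuous up to $t=0$. The constants $K,K_1,K_2,\dots$ depend only on the objects fixed in Section \ref{sec:model}.

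\subsection{Barriers and first estimates}

All our barriers $w$ are nondecreasing in time and satisfy $|\partial_yw|\le2$. By (E1)--(E3), such a function is a subsolution of \eqref{eq:v} wherever
\begin{equation}\label{eq:sub}
2\,\partial_tw+3\nu|\partial_yw|\le\partial^2_{yy}w+g(y,w),
\end{equation}
and a supersolution wherever
\begin{equation}\label{eq:super}
\tfrac12\,\partial_tw-3\nu|\partial_yw|\ge\partial^2_{yy}w+g(y,w)\qquad\hbox{and}\qquad w\le1-\nu\dist(y,\Z).
\end{equation}
The term $3\nu|\partial_yw|$ can be dropped where $\eta\le w\le1-\eta$. We compare $w$ with $v$ by means of Proposition \ref{prop:comparison}. Thus \eqref{eq:sub} needs to be checked only where $w>v$, subsolutions may have convex corners, and supersolutions may have concave ones.

The first lemma provides the small front, and a point from which the main front can start.

\begin{lemma}\label{lem:start}
Suppose that $v(0,y)\ge1/2$ for $|y-y_k|\le z_*+1$. Then, for every $t\ge0$,
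\[
v(t,y)\ge3p/4\quad\hbox{for $|y-y_k|\le c_0t/4$},\qquad\hbox{and}\qquad v(t,y_k)\ge1/2.
\]
\end{lemma}

\begin{proof}
Extend $\varphi$ by $3p/4$ to the left of $0$ and by $0$ to the right of $z_*$, and let $w(t,y):=\varphi(|y-y_k|-c_0t/4)$. Where $0<w<3p/4$, property (G1) gives
\[
\partial^2_{yy}w+g(y,w)\ge c_0|\varphi'|\ge2\,\partial_tw+3\nu|\partial_yw|.
\]
On the plateau $w=3p/4$, inequality \eqref{eq:sub} holds because $g(y,3p/4)>0$. The first assertion follows.

Now let $w(y):=\frac12(1-s^2)^2$, where $s:=y-y_k\in[-1,1]$. Then $|w'|\le1$ and $w''=6s^2-2$. If $s^2\ge3/4$, then $w''\ge5/2$ and $g_0(w)\ge-1$. Otherwise $w\in[1/32,1/2]$, so $g_0(w)\ge6$. By (G2), inequality \eqref{eq:sub} holds in both cases, and $v(t,\cdot)\ge w$ for all $t$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $0<a<b<1$, $\gamma>0$, $A\ge\max\{1,6/\gamma\}$ and $I:=[\bar y-A,\bar y+A]$. Suppose that $g\ge\gamma$ in $I\times[a,b]$ and $v\ge a$ in $[t_0,+\infty)\times I$. Then $v(t,\bar y)\ge b$ for all $t\ge t_0+4/\gamma$.
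\end{lemma}

\begin{proof}
For $t_1\ge t_0$, consider
\[
w(t,y):=a+\frac\gamma4(t-t_1)-\frac{(y-\bar y)^2}{A^2}\qquad\hbox{in $\big[t_1,\,t_1+4(b-a)/\gamma\big]\times I$}.
\]
We have $w\le v$ on the parabolic boundary. Where $w>v$ we have $w\in[a,b]$, and \eqref{eq:sub} follows from $\gamma/2+6\nu/A+2/A^2\le\gamma/2+3/A\le\gamma$. Hence $v(\cdot,\bar y)\ge b$ at the final time. Since $t_1\ge t_0$ is arbitrary, this proves the lemma.
\end{proof}

We can now show that the main front crosses any tile in bounded time, provided the solution ahead of it has almost reached $q$.

\begin{lemma}\label{lem:relay}
Suppose that, for all $t\ge t_0$, we have $v(t,y_k)\ge1/2$ and $v(t,\cdot)\ge q-\eta$ in $[y_k,y_{k+2}]$. Then, for all $t\ge t_0+17L^2$,
\[
v(t,\cdot)\ge1/32\quad\hbox{in $[y_k,y_{k+1}]$}\qquad\hbox{and}\qquad v(t,y_{k+1})\ge1/2.
\]
The symmetric statement, with $y_{k-1},y_{k-2}$ in place of $y_{k+1},y_{k+2}$, also holds.
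\end{lemma}

\begin{proof}
For $t_1\ge t_0$, consider
\[
w(t,y):=q-\eta+\frac14\left(\frac{t-t_1}{16L^2}-\frac{y-y_k}{2L}\right)_+^2\qquad\hbox{in $[t_1,t_1+16L^2]\times[y_k,y_{k+2}]$}.
\]
Since $w\le1/2$, we have $w\le v$ on the parabolic boundary. Where $w>v$, the expression in parentheses lies in $(0,1]$. There, by (G1),
\[
2\,\partial_tw+3\nu|\partial_yw|-g(y,w)\le\frac1{16L^2}+4\eta\le\frac1{8L^2}=\partial^2_{yy}w.
\]
So $w\le v$. At the final time, $w\ge1/32$ in $[y_k,y_{k+1}+1]$. Thus $v\ge1/32$ in this interval for all $t\ge t_0+16L^2$. We conclude by (G2) and Lemma \ref{lem:lift}, with $a=1/32$, $b=1/2$, $\gamma=6$ and $A=1$. The argument is unchanged in the opposite direction.
\end{proof}

\subsection{Behavior of solutions on a run of plain tiles}

We first bound from above the time that the state $q$ needs to fill the space between two marked tiles. Only the passage of the small front is assumed.

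\begin{prop}\label{prop:fill}
Let the tiles $i<j$ be marked, and let the $r:=j-i-1\ge0$ tiles between them be plain. If $v\ge3p/4$ in $[t_0,+\infty)\times[iL,(j+1)L]$, then
\[
v(t,\cdot)\ge q-\eta\quad\hbox{in $[iL+6,jL+6]$}\qquad\hbox{for all $t\ge t_0+K_1\Lambda^r$}.
\]
\end{prop}

\begin{proof}
By (G3) and Lemma \ref{lem:lift}, we have $v\ge q+\eta$ at the points $iL+6$ and $jL+6$ for $t\ge t_0+1$. Move the origin of time to $t_0+1$ and the origin of space to $(i+1)L-1-d$. The interval $[iL+6,jL+6]$ becomes $[-\ell',R]$, where $0<\ell'<L$ and $0<R\le(r+1)L$. By (G3),
\begin{equation}\label{eq:zones}
g\ge0\quad\hbox{in $[-\ell',0]\times[p/2,1]$},\qquad\quad g(y,\cdot)\ge g_0\quad\hbox{for $y\in[0,R]$}.
\end{equation}

\noindent{\bf Step 1: a moving layer.}
Let $\mu:=\eta e^{-L}/2$. Fix $c>0$, independent of $R$, such that
\begin{equation}\label{eq:c}
c\le\tfrac12\mu e^{-z_0}\qquad\hbox{and}\qquad cp\,(2\|m'\|_\infty+1)\le\mu.
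\end{equation}
In particular $c\le\eta/4$. Set $\Delta(y):=\dist\big(y,\R\setminus(0,R)\big)$ and $t_1:=c^{-1}\big(R/2+\log(p/\mu)\big)>0$. Let $\xi:\R\to\R$ solve
\[
\xi'=-c\,e^{-\Delta(\xi)},\qquad\xi(t_1)=R+z_0.
\]
Since $\Delta$ is $1$-Lipschitz and $|\xi'|\le c$, we have $|\xi'(t-s)|\le e^{cs}|\xi'(t)|$ for $s\ge0$. Write $V(t,y):=U(y-\xi(t))$, denote by $P_s$ the heat semigroup on $\R$, and define
\[
W(t,\cdot):=\frac12\int_0^{+\infty}e^{-s/2}\,P_{s/2}\big[m(V(t-s,\cdot))\big]\,ds.
\]
This is the unique bounded solution of
\begin{equation}\label{eq:W}
2\,\partial_tW-\partial^2_{yy}W+W=m(V)\qquad\hbox{in $\R\times\R$}.
\end{equation}
From the formula and \eqref{eq:U}, we get $p\le W\le q$, $\partial_yW\ge0$ and $0\le\partial_tW\le cp\|m'\|_\infty$. The bounded function $V-W$ solves \eqref{eq:W} with right-hand side $2|\xi'(t)|U'(y-\xi(t))$. The same representation formula, together with $c\le1/4$, gives
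\begin{equation}\label{eq:lag}
0\le V-W\le p\int_0^{+\infty}e^{-s/2}|\xi'(t-s)|\,ds\le4p\,|\xi'(t)|\le c\,e^{-\Delta(\xi(t))}.
\end{equation}

\noindent{\bf Step 2: the subsolution.}
For $t\ge0$ and $y\in[-\ell',R]$, set
\[
w(t,y):=W\big(t,\max\{y,0\}\big)+B(y)-\sigma(t),\qquad B(y):=\mu\big(e^{-y}+e^{y-R}\big),\qquad\sigma(t):=\frac p2e^{-ct}.
\]
We have $0<B\le\eta$, so $p/2\le w\le q+\eta$. In particular $w\le v$ at both endpoints, and the gradient term in \eqref{eq:sub} can be dropped. Since $\xi(0)>R+z_0$, inequality \eqref{eq:lag} yields
\[
w(0,\cdot)\le9p/8+\eta-p/2\le3p/4\le v(0,\cdot).
\]
At $y=0$ the slope of $w$ jumps upwards, because $\partial_yW\ge0$. For $y<0$, inequality \eqref{eq:sub} follows from \eqref{eq:zones} and
\[
2\,\partial_tw\le2cp\|m'\|_\infty+cp\le\mu\le B=\partial^2_{yy}w.
\]
For $y>0$, we get from \eqref{eq:zones} and \eqref{eq:W} that
\[
2\,\partial_tw-\partial^2_{yy}w-g(y,w)\le m(V)-m(w)-(1-2c)\sigma.
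\]
It remains to show that $m(w)\ge m(V)$ for $0<y\le R$. Let $z:=y-\xi(t)$, and recall \eqref{eq:m}.

If $z\le-z_0$, then $m(V)=p\le m(w)$, because $w\ge p/2$. If $z>-z_0$, then $\xi(t)<R+z_0$. Hence $t>t_1$, and
\[
\sigma(t)\le\tfrac12\mu e^{-R/2}\le\tfrac12\mu e^{-\Delta(y)}\le\tfrac12B(y).
\]
When $-z_0<z\le z_0$, we deduce from \eqref{eq:c} and \eqref{eq:lag} that
\[
B-\sigma\ge\tfrac12\mu e^{-\Delta(y)}\ge\tfrac12\mu e^{-z_0}e^{-\Delta(\xi(t))}\ge V-W,
\]
that is, $w\ge V$. When $z>z_0$, we have $w\ge W\ge15p/8-c\ge7p/4$, so $m(w)=q$. Therefore $w$ is a subsolution, and $w\le v$ for all $t\ge0$.\smallskip

\noindent{\bf Step 3: conclusion.}
Choose $z_1>0$ with $U(z_1)\ge q-\eta/2$. Once $\xi(t)\le-z_1$, we have $\sigma\le B$ and $w\ge U(z_1)-c\ge q-\eta$ in $[-\ell',R]$. This holds from the time
\[
t_1+\frac1c\int_{-z_1}^{R+z_0}e^{\Delta(y)}\,dy\le t_1+\frac{z_0+z_1+2e^{R/2}}c
\]
onwards. The right-hand side is bounded by a constant multiple of $e^{R/2}\le\Lambda^{r+1}$.
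\end{proof}

The next result shows that the main front is held back for a time of the same order.

\begin{prop}\label{prop:block}
There exist $r_*\in\N$ and $K_2$ with the following property. Suppose that the tile $i$ is marked, that the next $r\ge r_*$ tiles are plain, and that $v(0,\cdot)=0$ in $[iL,+\infty)$. Then
\[
v\le\hat q\qquad\hbox{in $\big[0,\Lambda^r/K_2\big]\times\big[(i+1)L,+\infty\big)$}.
\]
\end{prop}

\begin{proof}
Move the origin to the integer $(i+1)L-1$ and set $R:=rL$. Then $g(y,\cdot)=g_0$ for $y\in[0,R]$, and the interval appearing in (G4) becomes $[-\ell,0]$. Let $T:=e^{R/2}/K_2=\Lambda^r/K_2$. We build a supersolution in $[0,T]\times[-\ell,+\infty)$.\smallskip

\noindent{\bf Step 1: the half-line $y\ge0$.}
Let $\xi(t):=R/2-t/T$, so that $R/2-1\le\xi\le R/2$. For $y\in[0,R]$, set
\[
w(t,y):=U(y-\xi(t))+B(y),\qquad B(y):=\beta\big(e^{-y}+e^{y-R}\big)\le p/16.
\]
Since $\beta>2\eta$, we can choose $r_*$ so large that, for all $t\in[0,T]$,
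\begin{equation}\label{eq:ends}
p<w(t,0)<q,\qquad\partial_yw(t,0)<-\beta/2,\qquad w(t,R)>\hat q.
\end{equation}
Write $z:=y-\xi(t)$. Where $w\le\hat q$, equation \eqref{eq:U} gives
\[
\partial^2_{yy}w+g_0(w)=m\big(U(z)+B\big)-m\big(U(z)\big).
\]
By \eqref{eq:m}, this vanishes if $|z|\ge z_0$. If $|z|\le z_0$, it is at most $2\beta\|m'\|_\infty e^{z_0+1}e^{-R/2}$. On the other hand, $\partial_tw=K_2e^{-R/2}U'(z)>0$. Since $U'$ is bounded below in $[-z_0,z_0]$, we can fix $K_2$ so that $w$ is a supersolution where $w\le\hat q$. By (G1), the constant $\hat q$ is a supersolution everywhere. Define
\[
\bar w:=\min\{w,\hat q\}\quad\hbox{for $0\le y\le R$},\qquad\quad\bar w:=\hat q\quad\hbox{for $y\ge R$}.
\]
By \eqref{eq:ends}, $\bar w$ is a supersolution for $y>0$, and it agrees with $w$ near $y=0$.\smallskip

\noindent{\bf Step 2: the gap.}
For each $t$, define $\bar w(t,\cdot)$ in $[-\ell,0]$ by
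\[
\partial^2_{yy}\bar w=-\Gamma(y)-\eta,\qquad\bar w(t,-\ell)=1,\qquad\bar w(t,0)=w(t,0).
\]
Then $\partial_t\bar w\ge0$. The mean slope of $\bar w(t,\cdot)$ is $-(1-w(t,0))\beta/4$, which lies in $[-\beta/4,-\beta/5]$. By (G4), the oscillation of the slope is at most $\beta/8+\eta\ell<\beta/7$. Hence
\[
-\beta/2<\partial_y\bar w<-\beta/20\qquad\hbox{in $[-\ell,0]$}.
\]
Since $\ell$ is an integer and $\nu\le\beta/20$, it follows that
\[
p\le\bar w\le1-\frac\beta{20}(y+\ell)\le1-\nu\dist(y,\Z).
\]
Moreover $\partial^2_{yy}\bar w+g(y,\bar w)\le-\eta\le-3\nu|\partial_y\bar w|$, so \eqref{eq:super} holds in the gap. By \eqref{eq:ends}, the corner of $\bar w$ at $y=0$ is concave.

Finally, $v\le\bar w$ for $t=0$ and for $y=-\ell$. By \eqref{eq:tail}, the same holds for all large $y$, uniformly in $t\le T$. We conclude that $v\le\bar w$ in $[0,T]\times[-\ell,+\infty)$.
\end{proof}

\subsection{Passage times}

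For $n\in\N$, let $R_n(\omega)$ be the largest number of consecutive zeros in $(\omega_{-3n},\dots,\omega_{3n})$. Let $r_n(\omega)$ be the largest $r$ such that the word $10^r$, a one followed by $r$ zeros, occurs in $(\omega_n,\dots,\omega_{2n-1})$. We set $r_n:=0$ if there is no such $r$. The following estimate is all that we will use about the equation.

\begin{theorem}\label{thm:det}
There is $K\ge1$ with the following property. For every $u_0\in\mathscr I(D)$ and $\lambda\in[\delta,1)$ there is $n_0$ such that, for all $n\ge n_0$ and all $\omega\in\Omega$:
\begin{itemize}
\item[(a)] if $R_n<n$ and $t\ge K(n+\Lambda^{R_n})$, then $X^-_\lambda(t)\ge nL$;
\item[(b)] if $1\le t\le\Lambda^{r_n}/K$, then $X^+_\lambda(t)\le2nL$.
\end{itemize}
\end{theorem}

\begin{proof}
The datum $u_0$ lies between two continuous elements of $\mathscr I(D-1)$. By comparison, it suffices to treat such data. Let $v$ be associated with $u$ as in Proposition \ref{prop:reduction}. By \eqref{eq:Phi}, the bound $|Y(x)-x|\le1$ and the choice of $D$, the hypothesis of Lemma \ref{lem:start} holds for some $k$ depending only on $u_0$. Take $n_0\ge|k|+2$ so large that $u_0=0$ in $[n_0L,+\infty)$.

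(a) By Lemma \ref{lem:start}, we have $v\ge3p/4$ in $[-4nL,4nL]$ for $t\ge K_3n$. Since $R_n<n$, there is a marked tile with index in $[-3n,-2n]$ and another with index in $[2n,3n]$. Apply Proposition \ref{prop:fill}, with the same initial time $K_3n$, to all the pairs of consecutive marked tiles between these two. We obtain
\[
v(t,\cdot)\ge q-\eta\quad\hbox{in $[-2nL+6,2nL+6]$}\qquad\hbox{for all $t\ge K_3n+K_1\Lambda^{R_n}$}.
\]
Recall that $v(t,y_k)\ge1/2$ at all times. Starting from $y_k$, we apply Lemma \ref{lem:relay} at most $3n$ times in each direction, and get
\[
v(t,\cdot)\ge1/32\quad\hbox{in $[y_{-2n+2},\,y_{2n-1}]$}\qquad\hbox{for all $t\ge K_4(n+\Lambda^{R_n})$}.
\]
Let $a:=1/32$, $b:=\max\{\lambda,1-\eta/4\}$ and $\gamma:=\min_{[a,b]}g_1>0$. Enlarge $n_0$ so that $4/\gamma\le n_0$ and $\max\{1,6/\gamma\}\le(n_0-3)L$. By (G1) and Lemma \ref{lem:lift}, we have $v\ge b$ in $[-nL,nL]$ for $t\ge(K_4+1)(n+\Lambda^{R_n})$. Since $Y$ fixes the integers, \eqref{eq:Phi} shows that $u\ge\lambda$ in the same set.

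(b) Take $K\ge\max\{K_2,\Lambda^{r_*}\}$. The assumption forces $r_n\ge r_*$, so Proposition \ref{prop:block} applies with $r=r_n$ and some $i\in[n,2n-1]$. For $x\ge2nL$ we get $u(t,x)\le\hat q+\nu<3p\le\lambda$.
\end{proof}

\section{The nonexistence of the speed}\label{sec:random}

\subsection{Longest runs}

We need the following standard bounds. For $\alpha\in(0,1)$ let $\gamma:=\log\alpha/\log\alpha_c$, so that $\alpha=\Lambda^{-\gamma}$.

\begin{lemma}\label{lem:runs}
Let $1<h\le\Lambda^{n/2-1}$ and $\mu:=\frac12\alpha(1-\alpha)\,n\,h^{-\gamma}$. Then
\[
\P_\alpha\big(\Lambda^{R_n}\ge h\big)\le7n\,h^{-\gamma}\qquad\hbox{and}\qquad\P_\alpha\big(\Lambda^{r_n}\ge h\big)\ge\frac\mu{1+\mu}.
\]
\end{lemma}

\begin{proof}
Let $r$ be the least integer with $\Lambda^r\ge h$. Then $1\le r\le n/2$ and $\alpha h^{-\gamma}\le\alpha^r\le h^{-\gamma}$. The first inequality is a union bound. For the second, let $S$ be the number of occurrences of $10^r$ in $(\omega_n,\dots,\omega_{2n-1})$. Then $\EE S=(n-r)(1-\alpha)\alpha^r\ge\mu$. Occurrences at two different positions are incompatible if they overlap, and independent otherwise. So $\EE S^2\le\EE S+(\EE S)^2$, and we conclude from $\P_\alpha(S>0)\ge(\EE S)^2/\EE S^2$.
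\end{proof}

In every application below, $h$ tends to infinity and grows at most polynomially in $n$. For large $n$, the hypothesis of the lemma is thus satisfied, and $\Lambda^{R_n}\le h$ implies $R_n<n$. Since $X^-_\lambda\le X\le X^+_\lambda$, both bounds in Theorem \ref{thm:det} apply to $X$. The constant $C$ is chosen at the end, large enough in terms of $K$ and $L$.

\subsection{Proof of Theorem \ref{thm:main}}

Here $\alpha=\alpha_c$, so $\gamma=1$.\smallskip

(i) Fix $j\in\N$. The events $\{\Lambda^{r_n}\ge Kjn\}$, for $n=2^k$, depend on disjoint sets of coordinates. By Lemma \ref{lem:runs}, their probabilities are bounded away from zero for large $k$. Almost surely, infinitely many of them occur. For the corresponding large $n$, Theorem \ref{thm:det}-(b) gives $X(t)/t\le2L/j$ at $t=jn$. Since $j$ is arbitrary, $\liminf_{t}X(t)/t=0$ almost surely.

Next, the event $E_n:=\{\Lambda^{R_n}<14n\}$ has probability at least $1/2$ for large $n$. So does the event $E$ that infinitely many $E_n$ occur. Consider the set of sequences with infinitely many ones in both directions, which is a tail event of probability one. On this set, a change of finitely many coordinates alters only finitely many finite runs, so it does not affect $E$. By Kolmogorov's zero-one law, $\P_{\alpha_c}(E)=1$. If $E_n$ occurs and $n$ is large, Theorem \ref{thm:det}-(a) gives
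\[
X^-_\lambda(t)\ge nL\qquad\hbox{for all $t\ge15Kn$}.
\]
Hence, on $E$, we have $\limsup_tX(t)/t\ge L/(15K)$. We also have $X^-_\lambda(t)\to+\infty$ for every $\lambda<1$, which means that $u(t,\cdot)\to1$ locally uniformly.\smallskip

(ii) Fix $s\in(0,1/(2K)]$ and let $t$ be large. First take $n:=\lfloor st/L\rfloor+1$, so that $n\le st<nL$. If $\Lambda^{R_n}<t/(2K)$, then $t\ge K(n+\Lambda^{R_n})$, and so $X(t)>st$. By Lemma \ref{lem:runs},
\[
\P_{\alpha_c}\big(X(t)\le st\big)\le14Kn/t\le14Ks.
\]
Now take $n:=\lfloor st/(2L)\rfloor$ and $h:=Kt$. If $\Lambda^{r_n}\ge h$, then $X(t)\le2nL\le st$. As $t\to+\infty$, the number $\mu$ in Lemma \ref{lem:runs} tends to $\alpha_c(1-\alpha_c)s/(4KL)<1$. For large $t$, we conclude that
\[
\P_{\alpha_c}\big(X(t)\le st\big)\ge\frac{\alpha_c(1-\alpha_c)}{8KL}\,s.
\]
The lower bound rules out convergence of $X(t)/t$ to a positive constant along any sequence, and the upper bound rules out convergence to zero.\qed

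\subsection{Proof of Theorem \ref{thm:other}}

(i) Fix $\eps\in(0,1/\gamma)$. By Lemma \ref{lem:runs} and the Borel--Cantelli lemma, almost surely
\[
\Lambda^{R_n}\le n^{1/\gamma+\eps}\qquad\hbox{and}\qquad\Lambda^{r_n}\ge n^{1/\gamma-\eps}\qquad\hbox{for all large dyadic $n$}.
\]
If $\alpha<\alpha_c$, then $\gamma>1$, and we may assume $1/\gamma+\eps\le1$. Apply Theorem \ref{thm:det}-(a) with the largest dyadic $n\le t/(2K)$. It gives $X(t)\ge Lt/(4K)$ for large $t$.

If $\alpha>\alpha_c$, then $\gamma<1$. Apply Theorem \ref{thm:det}-(a) with the largest dyadic $n$ such that $2Kn^{1/\gamma+\eps}\le t$, and Theorem \ref{thm:det}-(b) with the smallest dyadic $n$ such that $n^{1/\gamma-\eps}\ge Kt$. We find that all the limit points of $\log X(t)/\log t$ lie between $(1/\gamma+\eps)^{-1}$ and $(1/\gamma-\eps)^{-1}$. Now let $\eps\to0^+$ along a sequence.\smallskip

(ii) By a theorem of Parthasarathy \cite{Par61}, the invariant measures carried by single periodic orbits are dense in $\mathscr M$, and the ergodic measures form a dense $G_\delta$ subset of $\mathscr M$. For $j\in\N$, let $\mathscr O_j$ be the set of $\P\in\mathscr M$ for which there exist $n,n'>j$ with
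\[
\P\big(\Lambda^{R_n}\le n\big)>1-1/j\qquad\hbox{and}\qquad\P\big(\Lambda^{r_{n'}}\ge Kjn'\big)>1-1/j.
\]
These events depend on finitely many coordinates, so $\mathscr O_j$ is open.

To see that it is dense, consider the periodic measure generated by a finite word $\mathbf a$. It is the limit, as $k\to+\infty$, of the periodic measures generated by the words $\mathbf a^k10^{\lfloor\sqrt k\rfloor}$. Under each of these the runs of zeros are bounded, so the first condition holds for large $n$. Let $n'$ be twice the length of the word. Then $r_{n'}\ge\lfloor\sqrt k\rfloor$ almost surely, while $n'$ grows linearly in $k$. So the second condition holds for large $k$.

By Baire's theorem, the ergodic measures in $\bigcap_j\mathscr O_j$ form a dense $G_\delta$ set. For such a measure, let $n_j,n_j'$ be as in the definition of $\mathscr O_j$, and set $t_j:=2Kn_j$ and $t_j':=jn_j'$. By Theorem \ref{thm:det}, for large $j$ each of the inequalities
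\[
X(t_j)/t_j\ge L/(2K),\qquad\quad X(t'_j)/t'_j\le2L/j
\]
holds with probability greater than $1-1/j$.\qed

\appendix

\section{Proof of Proposition \ref{prop:reduction}}\label{app:reduction}

We add to $g$ a large, rapidly oscillating term which makes it bistable. This term is affine in $v$ away from $0$ and $1$, so in that range a change of variables removes it exactly. All the estimates below are uniform in $\omega$, because there are only two tiles.\smallskip

\noindent{\bf Step 1: the oscillating term.}
Let $\zeta:[0,1]\to[0,1]$ be smooth, symmetric about $1/2$ and nondecreasing in $[0,1/2]$. We require $\zeta=0$ in $[0,\eta/4]$, $\zeta=1$ in $[\eta/2,1/2]$, and $\zeta(v)=e^{-1/(v-\eta/4)}$ in a right neighborhood of $\eta/4$. For $M>0$, set
\[
h(z,v):=\cos z-\big(v-\tfrac12\big)\cos2z,\qquad F(y,z,v):=g(y,v)+M\zeta(v)\,h(z,v).
\]
We claim that, for $M$ large enough,
\begin{equation}\label{eq:simple}
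\partial_vF>0\qquad\hbox{whenever $F=0$ and $0<v<1$}.
\end{equation}
Let $G:=\sup(|g|+|\partial_vg|)$. At such a zero we have $\zeta(v)>0$, since $g\ne0$ at the points of $(0,1)$ where $\zeta$ vanishes. Thus $h=-g/(M\zeta)$. Since $g$ and $\zeta'$ have opposite signs wherever $\zeta'\ne0$, we get
\[
\partial_vF=\partial_vg-M\zeta\cos2z+|g|\,|\zeta'|/\zeta.
\]
If $M\zeta\ge10G$, then $|h|\le1/10$. Hence $|\cos z|\le3/5$ and $-\cos2z\ge1/4$, so that $\partial_vF\ge-G+5G/2>0$. If $M\zeta<10G$ and $M$ is large, then $v$ is so close to $\eta/4$ or to $1-\eta/4$ that $|\zeta'|/\zeta>44G/\eta$ and $|g|\ge\eta/4$. In this case $\partial_vF>-G-10G+11G=0$. This proves \eqref{eq:simple}.

We fix such an $M$, with $M\ge4(G+3)$. By compactness, there is $\kappa_0>0$ such that
\begin{equation}\label{eq:open}
\max\{|F|,\partial_vF\}\ge\kappa_0\qquad\hbox{for all $y,z$ and all $v\in[\eta/4,1-\eta/4]$}.
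\end{equation}
Moreover, since $h(0,\cdot)\ge1/2$ and $\int_0^1\zeta\ge1/2$,
\begin{equation}\label{eq:mass}
\int_0^1F(y,0,v)\,dv\ge M/4-G\ge3.
\end{equation}

\noindent{\bf Step 2: the change of variables.}
For large $N\in2\pi\N$, define
\[
\Phi(x,v):=v+\frac M{N^2}\,\zeta(v)\Big(\cos Nx-\tfrac14\big(v-\tfrac12\big)\cos2Nx\Big),
\]
\[
\psi(x):=1-\frac M{4N^2}\cos2Nx,\qquad Y(x):=\int_0^x\psi^{-2}\Big/\int_0^1\psi^{-2}.
\]
The functions $\Phi$ and $Y(x)-x$ are $1$-periodic in $x$, and $Y$ fixes the integers. As $N\to+\infty$, the quantities
\[
\Phi-v,\qquad\partial_v\Phi-1,\qquad\partial^2_{vv}\Phi,\qquad\partial^2_{xv}\Phi,\qquad Y'-1,\qquad Y''
\]
tend to zero uniformly. In particular, for large $N$, each $\Phi(x,\cdot)$ is a diffeomorphism of $[0,1]$ satisfying \eqref{eq:Phi}. We define a tiled function $\tilde f$ by
\begin{equation}\label{eq:ftilde}
\tilde f\big(x,\Phi(x,v)\big):=\partial_v\Phi(x,v)\,Y'(x)^2\,g(Y(x),v)-\partial^2_{xx}\Phi(x,v).
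\end{equation}
If $u(t,x)=\Phi(x,v(t,Y(x)))$, then $\partial_tu=\partial_v\Phi\,\partial_tv$ and
\[
\partial^2_{xx}u=\partial^2_{xx}\Phi+\big(2\,\partial^2_{xv}\Phi\,Y'+\partial_v\Phi\,Y''\big)\partial_yv+\partial^2_{vv}\Phi\,(Y')^2(\partial_yv)^2+\partial_v\Phi\,(Y')^2\,\partial^2_{yy}v.
\]
So $u$ solves \eqref{eq:RD} with reaction $\tilde f$ if and only if $v$ solves \eqref{eq:v} with $b_0=0$ and
\[
\rho=\frac1{(Y')^2},\qquad b_1=\frac{2\,\partial^2_{xv}\Phi\,Y'+\partial_v\Phi\,Y''}{\partial_v\Phi\,(Y')^2},\qquad b_2=\frac{\partial^2_{vv}\Phi}{\partial_v\Phi},
\]
evaluated at $x=Y^{-1}(y)$. For $v\in[\eta,1-\eta]$ we have $\partial_v\Phi=\psi$. Hence $b_2=0$ there, and the numerator of $b_1$ equals $(\psi^2Y')'/\psi=0$. Thus (E1) and (E2) hold for large $N$.

Since $-\partial^2_{xx}\Phi=M\zeta(v)h(Nx,v)$, the difference between the right-hand side of \eqref{eq:ftilde} and $F(Y(x),Nx,v)$ tends to zero uniformly, together with its derivative in $v$. By \eqref{eq:open}, for large $N$ we have $\partial_u\tilde f\ge\kappa_0/4$ at every zero of $\tilde f(x,\cdot)$ in $[\eta/4,1-\eta/4]$. Furthermore, $\tilde f=-(Y')^2u$ for $u\le\eta/4$ and $\tilde f=(Y')^2(1-u)$ for $u\ge1-\eta/4$. Hence $\tilde f(x,\cdot)$ has exactly one zero in $(0,1)$, and (B1) and (B2) hold. By \eqref{eq:mass}, we may also assume that $\int_0^1\tilde f(x,u)\,du\ge2$ for all $x\in\Z$. We fix such an $N$.\smallskip

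\noindent{\bf Step 3: positivity of the integral.}
Choose $r\in(0,1/4)$ such that $\int_0^1\tilde f(x,u)\,du\ge1$ whenever $\dist(Y(x),\Z)\le2r$. Let $\chi\ge0$ be smooth and $1$-periodic, with $\chi(y)=0$ if $\dist(y,\Z)\le r$ and $\chi(y)=1$ if $\dist(y,\Z)\ge2r$. Let $J\ge0$ be smooth, with compact support in $(1-\nu r,1)$ and with integral $1+\sup|\tilde f|$. Set
\[
f(x,u):=\tilde f(x,u)+\chi(Y(x))\,J(u).
\]
Then $\int_0^1f(x,u)\,du\ge1$ for every $x$. Since $\nu r<\eta/4$, on the support of $J$ we have $\tilde f>0$ and $\Phi(x,v)=v$. So (B1) and (B2) are preserved, and the equation for $v$ only acquires the term $b_0(y,v):=\rho(y)\chi(y)J(v)\ge0$. If $b_0(y,v)\ne0$, then $\dist(y,\Z)>r$ and $v>1-\nu r$. This gives (E3).\qed

\section{PDE results}\label{app:PDE}

For every measurable $u_0:\R\to[0,1]$, equation \eqref{eq:RD} has a unique solution with values in $[0,1]$. It is smooth for $t>0$, it depends monotonically on $u_0$, and it is continuous up to $t=0$ if $u_0$ is continuous. If $u_0=0$ in $[x_0,+\infty)$, comparison with a linear equation gives
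\begin{equation}\label{eq:tail}
u(t,x)\le\exp\big((1+\|\partial_uf\|_\infty)\,t-(x-x_0)\big).
\end{equation}
In particular, the corresponding function $v$ tends to $0$ as $y\to+\infty$, locally uniformly in $t$.

We have used the comparison principle in the following form.

\begin{prop}\label{prop:comparison}
Let $Q=[t_0,t_1]\times I$, where $I$ is a compact interval. Let $v:Q\to[0,1]$ be continuous, and a classical solution of \eqref{eq:v} for $t>t_0$. Let $w:Q\to(-\infty,1]$ be Lipschitz, with $w\le v$ on the parabolic boundary of $Q$. If $w$ is a viscosity subsolution of \eqref{eq:v} in the set $\{w>v\}$, then $w\le v$ in $Q$. The symmetric statement holds for nonnegative supersolutions.
\end{prop}

\begin{proof}
Suppose that $e^{-Nt}(w-v)$ has a positive maximum $\mu$, attained at $(\bar t,\bar y)$. This point is not on the parabolic boundary, and $v+\mu e^{Nt}$ touches $w$ from above there. In particular, $|\partial_yv(\bar t,\bar y)|$ is at most the Lipschitz constant of $w$. For gradients of this size, the right-hand side of \eqref{eq:v} is Lipschitz in the variable $v$, with a constant $N_0$ independent of $N$. Subtracting the equation for $v$ from the subsolution inequality, we get $\rho(\bar y)N\mu e^{N\bar t}\le N_0\mu e^{N\bar t}$. This is impossible for $N>2N_0$.
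\end{proof}

For the piecewise smooth barriers of Section \ref{sec:det}, it is enough to verify the differential inequality on each piece. Indeed, no smooth function touches from above at a convex corner. At a $C^1$ junction, the second derivative in $y$ of a function touching from above is at least each of the two one-sided second derivatives of the barrier. The same remarks apply to supersolutions with the inequalities reversed, and the minimum of two supersolutions is a supersolution.

\begin{thebibliography}{99}

\bibitem{ATY16} S.~N. Armstrong, H.~V. Tran and Y. Yu, \emph{Stochastic homogenization of nonconvex Hamilton-Jacobi equations in one space dimension}, J. Differential Equations 261 (2016), 2702--2737.

\bibitem{AW78} D.~G. Aronson and H.~F. Weinberger, \emph{Multidimensional nonlinear diffusion arising in population genetics}, Adv. Math. 30 (1978), 33--76.

\bibitem{BN12} H. Berestycki and G. Nadin, \emph{Spreading speeds for one-dimensional monostable reaction-diffusion equations}, J. Math. Phys. 53 (2012), 115619.

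\bibitem{CP89} J. Carr and R.~L. Pego, \emph{Metastable patterns in solutions of $u_t=\epsilon^2u_{xx}-f(u)$}, Comm. Pure Appl. Math. 42 (1989), 523--576.

\bibitem{DHZ17} W. Ding, F. Hamel and X.-Q. Zhao, \emph{Bistable pulsating fronts for reaction-diffusion equations in a periodic habitat}, Indiana Univ. Math. J. 66 (2017), 1189--1265.

\bibitem{DGM14} A. Ducrot, T. Giletti and H. Matano, \emph{Existence and convergence to a propagating terrace in one-dimensional reaction-diffusion equations}, Trans. Amer. Math. Soc. 366 (2014), 5541--5566.

\bibitem{FM77} P.~C. Fife and J.~B. McLeod, \emph{The approach of solutions of nonlinear diffusion equations to travelling front solutions}, Arch. Ration. Mech. Anal. 65 (1977), 335--361.

\bibitem{FH89} G. Fusco and J.~K. Hale, \emph{Slow-motion manifolds, dormant instability, and singular perturbations}, J. Dynam. Differential Equations 1 (1989), 75--94.

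\bibitem{Gao16} H. Gao, \emph{Random homogenization of coercive Hamilton-Jacobi equations in 1d}, Calc. Var. Partial Differential Equations 55 (2016), Art. 30.

\bibitem{GF79} J. G\"artner and M.~I. Freidlin, \emph{On the propagation of concentration waves in periodic and random media}, Soviet Math. Dokl. 20 (1979), 1282--1286.

\bibitem{GM20} T. Giletti and H. Matano, \emph{Existence and uniqueness of propagating terraces}, Commun. Contemp. Math. 22 (2020), 1950055.

\bibitem{Jin26} G. Jin, \emph{Adding viscosity can destroy stochastic homogenization of quasiconvex Hamilton-Jacobi equations}, arXiv:2612.01450 (2026).

\bibitem{KKS75} H. Kesten, M.~V. Kozlov and F. Spitzer, \emph{A limit law for random walk in a random environment}, Compositio Math. 30 (1975), 145--168.

\bibitem{LK00} T.~J. Lewis and J.~P. Keener, \emph{Wave-block in excitable media due to regions of depressed excitability}, SIAM J. Appl. Math. 61 (2000), 293--316.

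\bibitem{LZ19} J. Lin and A. Zlato\v s, \emph{Stochastic homogenization for reaction-diffusion equations}, Arch. Ration. Mech. Anal. 232 (2019), 813--871.

\bibitem{LS05} P.-L. Lions and P.~E. Souganidis, \emph{Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media}, Comm. Partial Differential Equations 30 (2005), 335--375.

\bibitem{McK70} H.~P. McKean, \emph{Nagumo's equation}, Adv. Math. 4 (1970), 209--223.

\bibitem{NR09} J. Nolen and L. Ryzhik, \emph{Traveling waves in a one-dimensional heterogeneous medium}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1021--1047.

\bibitem{Par61} K.~R. Parthasarathy, \emph{On the category of ergodic measures}, Illinois J. Math. 5 (1961), 648--656.

\bibitem{ZZ22} Y.~P. Zhang and A. Zlato\v s, \emph{Long time dynamics for combustion in random media}, Arch. Ration. Mech. Anal. 243 (2022), 33--94.

\bibitem{Zil17} B. Ziliotto, \emph{Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample}, Comm. Pure Appl. Math. 70 (2017), 1798--1809.

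\bibitem{Z13} A. Zlato\v s, \emph{Generalized traveling waves in disordered media: existence, uniqueness, and stability}, Arch. Ration. Mech. Anal. 208 (2013), 447--480.

\bibitem{Z17} A. Zlato\v s, \emph{Existence and non-existence of transition fronts for bistable and ignition reactions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017), 1687--1705.

\end{thebibliography}

\end{document}
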